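# Modular invariance of the sinh-Gordon spectrum from the self-dual Baxter equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the levels defined by the thermodynamic Bethe Ansatz equations of the sinh-Gordon model, summed over all multi-particle states, give a partition function that depends only on the flat torus and not on the cycle chosen as space. This holds for every torus and every real coupling other than the self-dual one. The proof solves the self-dual $t$–$Q$ equation of the lattice model at $|q|=1$ and controls the scaling limit of its whole spectrum at once.

## 1 Introduction

Babelon, Kozlowski and Pasquier [1], following [2, 3], turned the self-dual $t$–$Q$ equations of the $q$-Toda and Toda$_2$ chains into quantisation conditions of thermodynamic Bethe Ansatz (TBA) type. They worked at $|q|<1$, with a Wronskian that mixes the two periods, and left $|q|=1$ aside. Their equations are limiting forms of the $t$–$Q$ equation of the lattice sinh-Gordon model [4], which at $|q|=1$ is meant to regularise a relativistic field theory. From it, Teschner [5] derived TBA equations for the finite-volume levels of that theory, extending the ground state equation of [6, 7].

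The TBA method rests on a principle of Al. Zamolodchikov [8]: on a Euclidean torus, either cycle may serve as space. Applied to the whole spectrum, this predicts an identity between two infinite sums, built from solutions of non-linear equations in two unrelated volumes. It is the basic test of whether such quantisation conditions describe a Euclidean-invariant theory. For free massive fields the identity is classical [9]. For interacting ones, Kostov [10] proposed a heuristic loop-gas description, but we know of no published proof. The probabilistic approach to the sinh-Gordon model [11, 12] is of a different nature and is not used here.

We prove this identity. The $Q$-operator, its Baxter equation and its Wronskian relation are due to Bytsko and Teschner [4], and the lattice integral equations to Teschner [5]. We rederive them in the form we need. We also need three facts left open in [5]: the Bethe roots are real, each set of quantum numbers occurs once, and the continuum equations are uniquely solvable in every volume. The central step is then an estimate, uniform over all lattice states, which allows the continuum limit to be taken under the trace.

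Section 2 states the results and reduces modular invariance to a scaling limit. Section 3 solves the Baxter equation, Section 4 counts the eigenvectors, and Section 5 takes the limit. Appendix A treats the continuum integral equations, and Appendix B collects the special functions.

## 2 The model and its quantisation conditions

The particle mass is $1$. We fix $0<b<1$ and set
$$\eta=\tfrac12(b^{-1}+b),\qquad \delta=\tfrac12(b^{-1}-b),\qquad \gamma=\frac{\pi b}{2\eta}\in(0,\tfrac\pi2),\qquad c_\omega(z)=2\cosh\pi\omega z .$$
For a meromorphic function $F$ we write $\bar F(u)=\overline{F(\bar u)}$.

### 2.1 The finite-volume levels

Let
$$\vartheta(\theta)=2\arctan\frac{\sinh\theta}{\sin\gamma},\qquad D(\theta)=\frac{\cosh\theta-\sin\gamma}{\cosh\theta+\sin\gamma},\qquad \varphi=\frac{\vartheta'}{2\pi},\qquad \psi=\frac{D'}{2\pi D}.$$
The two-particle $S$-matrix is $-e^{i\vartheta}$. The kernel $\varphi$ is positive, even, decreasing in $|\theta|$ and of integral $1$, while $\psi$ is odd.

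A *label* is a sequence of integers $\mathbf k=(k_1\le\dots\le k_M)$ with $M\ge0$. On a circle of length $R$, the equations of [5] are
$$Y(\theta)=e^{-R\cosh\theta}\prod_{j=1}^M D(\theta-\theta_j)\,e^{(\varphi*L)(\theta)},\qquad L=\log(1+Y),\tag{2.1}$$
$$R\sinh\theta_j+(\psi*L)(\theta_j)+\sum_{i=1}^M\vartheta(\theta_j-\theta_i)=2\pi k_j+\pi(2j-M-1).\tag{2.2}$$

**Proposition 1.** *For every $R>0$ and every label, (2.1)–(2.2) have exactly one solution with real $\theta_j$ and bounded real $L$.*

This is proved in Appendix A. The energy and momentum are
$$E_{\mathbf k}(R)=\sum_j\cosh\theta_j-\int L\cosh\theta\,\frac{d\theta}{2\pi},\qquad 
P_{\mathbf k}(R)=\sum_j\sinh\theta_j-\int L\sinh\theta\,\frac{d\theta}{2\pi}.$$
Integrate the logarithmic derivative of (2.1) against $L$. The terms $\int LY'/Y$ and $\int L\,\varphi'*L$ vanish, so $\sum_j(\psi*L)(\theta_j)=-R\int L\sinh\theta\,d\theta/2\pi$. Summing (2.2) then gives $P_{\mathbf k}=2\pi\sum_jk_j/R$.

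### 2.2 Modular invariance

For $\operatorname{Im}\tau>0$ define
$$\mathcal Z(R,\tau)=\sum_{\mathbf k}\exp\Big(-R\operatorname{Im}\tau\;E_{\mathbf k}(R)+iR\operatorname{Re}\tau\;P_{\mathbf k}(R)\Big).$$

**Theorem 1.** *The series converges absolutely, and*
$$\mathcal Z(R,\tau)=\mathcal Z\Big(|n_3\tau+n_4|\,R,\ \frac{n_1\tau+n_2}{n_3\tau+n_4}\Big)\qquad\text{for all }\begin{pmatrix}n_1&n_2\\ n_3&n_4\end{pmatrix}\in SL_2(\mathbb Z).$$
*Thus $\mathcal Z$ is a function of the flat torus $\mathbb C/R(\mathbb Z+\tau\mathbb Z)$. In particular,*
$$\sum_{\mathbf k}e^{-R'E_{\mathbf k}(R)}=\sum_{\mathbf k}e^{-RE_{\mathbf k}(R')}\qquad\text{for all }R,R'>0 .$$

We make two comments.

i) The equations depend on $\gamma$ only through $\sin\gamma$, so the theorem also covers $b>1$.

ii) Since $D<1$, monotone iteration of (2.1) gives $L_{\mathbf k}\le L_\emptyset$, and hence $E_{\mathbf k}\ge E_\emptyset+M$. So at fixed temperature $1/R'$,
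$$\sum_{\mathbf k}e^{-R'E_{\mathbf k}(R)}=e^{-RE_\emptyset(R')}\big(1+O(e^{-R})\big),\qquad R\to\infty .$$
This is Zamolodchikov's relation between the free energy and the ground state energy. Theorem 1 also gives all its corrections.

### 2.3 The lattice model

Let $W_a$ be the Faddeev–Volkov weight of Appendix B, and let $a^*=i\eta-a$. Take $s>0$, $|\xi|<\pi/2$ and $a=i\eta(\frac12-\frac\xi\pi)$. For odd $N,N'$ set
$$Z_{N,N'}=\int\!\!\prod_{(r,t)\in\mathbb Z_N\times\mathbb Z_{N'}}\!\! W_a(y_{r,t}-x_{r,t})\,W_a(y_{r,t}-x_{r+1,t+1})\,W_{a^*+s}(y_{r,t}+x_{r+1,t})\,W_{a^*-s}(y_{r,t}+x_{r,t+1})\,dx_{r,t}\,dy_{r,t}.$$
This is a staggered version of the model of [13]. The substitution $y_{r,t}=y'_{-t,-r}$, $x_{r,t}=x'_{1-t,1-r}$ shows that
$$Z_{N,N'}=Z_{N',N}.\tag{2.3}$$

Put $\Theta=\pi s/2\eta$ and $\Delta=2/\cosh\Theta$. Put also $u_0=2i\eta\xi/\pi$ and $\mathfrak z=\nu(u_0+s)\,\bar\nu(u_0-s)$, with $\nu$ as in (B.6). Let
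$$\mathfrak f(\tau)=e^{-i\pi\tau/24}\prod_{n\ge1}\big(1+e^{2\pi i\tau(n-1/2)}\big)$$
be Weber's function. It has no zeros and satisfies $\mathfrak f(-1/\tau)=\mathfrak f(\tau)$.

**Theorem 2.** *Let $\Delta\to0$, $N\Delta\to R$ and $N'\Delta\to R'$, and set $\tau=i(R'/R)e^{-i\xi}$. Then $\mathcal Z(R,\tau)$ converges absolutely, and*
$$\mathfrak z^{-NN'}Z_{N,N'}\longrightarrow|\mathfrak f(\tau)|^{-2}\,\mathcal Z(R,\tau).$$

The factor $|\mathfrak f|^{-2}$ comes from lattice modes at the edge of the Brillouin zone.

*Theorem 2 implies Theorem 1.* Exchanging $N$ and $N'$ replaces $(R,\tau)$ by $(R|\tau|,1/\bar\tau)$, and leaves $\mathfrak z$ and $|\mathfrak f|$ unchanged. So (2.3) gives $\mathcal Z(R,\tau)=\mathcal Z(R|\tau|,1/\bar\tau)$. The reflection $\theta\to-\theta$ permutes the solutions of (2.1)–(2.2), preserves $E$ and reverses $P$. Hence $\mathcal Z(R,\tau)=\mathcal Z(R,-\bar\tau)$. These two facts give invariance under $\tau\to-1/\tau$. Invariance under $\tau\to\tau+1$ holds because $RP\in2\pi\mathbb Z$. ∎

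## 3 Solution of the Baxter equation

We proceed in three steps:

i) we construct commuting compact $Q$-operators and find the functional equations of their eigenvalues;

ii) we locate the zeros of these eigenvalues, using both periods;

iii) we convert the Wronskian relation into integral equations.

Throughout, $N$ is odd and
$$\sigma=s+i\eta,\qquad \alpha=\frac{\sigma-u}2,\qquad\beta=\frac{\sigma+u}2,\qquad \rho(u)=W_s(u)=A(\alpha)A(\beta),\qquad\theta=\frac{\pi u}{2\eta}.$$

### 3.1 The $Q$-operator

For $|\operatorname{Im}u|<\eta$, let $\mathsf Y(u)$ act on $L^2(\mathbb R^N)$ with kernel
$$\prod_{r\in\mathbb Z_N}W_\alpha(x_r-y_r)\,W_\beta(x_{r+1}+y_r).$$
Set $\mathsf Q(u)=\mathsf Y(u)\Phi^{-1}$, where $\Phi$ is multiplication by the phase $\prod_rW_s(x_r+x_{r+1})$. Let $\Pi f(x)=f(-x)$ and $\mathsf p_r=(2\pi i)^{-1}\partial_{x_r}$.

Since $N$ is odd, the $2N$ arguments in the kernel are linearly independent. By (B.2) the kernel is $O(e^{-c(|x|+|y|)})$, locally uniformly in $u$. So $\mathsf Q(u)$ is Hilbert–Schmidt and holomorphic in $u$. It commutes with $\Pi$.

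**Proposition 2.** *The operators $\mathsf Q(u)$ and $\mathsf Q(v)^\dagger$ all commute. Moreover $\mathsf Q(u)=\rho(u)^N\,\mathsf U\,\mathsf Q(\bar u)^\dagger$, where $\mathsf U$ is a unitary commuting with them.*

*Proof.* The kernel of $\mathsf Y(\bar v)^\dagger$ is the transposed kernel with indices $\alpha(v)^*,\beta(v)^*$. So the kernel of $\mathsf Y(u)\mathsf Y(\bar v)^\dagger$ is a product of $N$ integrals (B.5). Their indices are $(\alpha(u),\alpha(v)^*,\beta(u),\beta(v)^*)$ and their points are $(x_r,x_r',-x_{r+1},-x'_{r+1})$. The ratios in (B.5) cancel around the chain, so
$$\rho(v)^N\,\mathsf Y(u)\mathsf Y(\bar v)^\dagger=\rho(u)^N\,\mathsf Y(v)\mathsf Y(\bar u)^\dagger .\tag{3.1}$$
This holds first for $\operatorname{Im}(u-v)>0$, and then everywhere by analyticity.

Next apply (B.4) with indices $(\beta^*,\alpha^*,\sigma)$ at the points $(x_r,-x_{r+1},y_r)$. Do this with $s-i\varepsilon$ in place of $s$, and let $\varepsilon\downarrow0$. With (B.3) we obtain
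$$\Phi^{-1}\mathsf Y(u)=\rho(u)^N\,\mathsf Y(\bar u)^\dagger\,\mathsf R\prod_rW_{-s}(\mathsf p_r),\qquad \mathsf Rf(x)=f(-x_2,\dots,-x_N,-x_1).$$
Thus $\mathsf Q(u)=\rho^N\mathsf Q(\bar u)^\dagger\mathsf U$, with $\mathsf U=\mathsf R\prod_rW_{-s}(\mathsf p_r)\Phi^{-1}$. Taking adjoints and using $\bar\rho=1/\rho$ gives $\mathsf Q(u)=\rho^N\mathsf U\mathsf Q(\bar u)^\dagger$. So $\mathsf U$ commutes with the family. Finally, $\mathsf Q(u)\mathsf Q(v)=\rho(v)^N\mathsf Y(u)\mathsf Y(\bar v)^\dagger\mathsf U$ is symmetric in $u,v$ by (3.1). ∎

The orthogonal complement of the common kernel therefore has an orthonormal basis of joint eigenvectors. From now on, an *eigenvector* is a joint eigenvector $\Psi$ whose eigenvalue $q(u)$ is not identically zero.

### 3.2 The dual Baxter equations and the Wronskian

**Proposition 3.** *An eigenvector has a definite parity $\epsilon=\pm1$. After multiplication by a constant phase, its eigenvalue $q$ has the following properties.*

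1. *It is meromorphic, with poles only on the rays $\pm(-s+i[\eta,\infty))$. The poles with $|\operatorname{Im}u|<\eta+1/b$ lie in $\pm(-s+i\eta+ib\mathbb N)$ and have order at most $N$.*
2. *Uniformly in horizontal strips, $q\sim2^{-1/2}e^{i\pi N\sigma u}$ as $\operatorname{Re}u\to+\infty$, and $q\sim\epsilon\,2^{-1/2}e^{-i\pi N\sigma u}$ as $\operatorname{Re}u\to-\infty$. Also $q=\rho^N\bar q$.*
3. *For $\omega\in\{b,1/b\}$ there is a Laurent polynomial $t_\omega$ in $e^{2\pi\omega u}$, of degree at most $(N-1)/2$, such that*
$$t_\omega(u)q(u)=c_\omega(u+s+\tfrac{i\omega}2)^Nq(u+i\omega)+c_\omega(u-s-\tfrac{i\omega}2)^Nq(u-i\omega).\tag{3.2}$$
4. *The self-dual Wronskian is*
$$\mathcal W(u):=q(u+i\eta)q(u-i\eta)+q(u+i\delta)q(u-i\delta)=W_\sigma(u)^N.\tag{3.3}$$

*Proof.* Choose a real $v$ with $q(v)\neq0$. Then $\Psi=q(v)^{-1}\mathsf Q(v)\Psi$ is integrable, and extends holomorphically to $|\operatorname{Im}x_r|<\eta/2$.

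*Asymptotics.* By (B.2), the kernel of $e^{\mp i\pi N\sigma u}\mathsf Y(u)$ stays bounded as $\operatorname{Re}u\to\pm\infty$ in a closed substrip. It tends to $\exp(\pm2\pi i\sum_ry_r(x_r+x_{r+1}))$. The map $x\mapsto(x_r+x_{r+1})_r$ has determinant $2$, so each limit is $2^{-1/2}$ times a unitary operator. The two limits differ by $\Pi$. Dominated convergence gives the parity and the asymptotics on substrips of $|\operatorname{Im}u|<\eta$, and this fixes the phase of $q$. By Proposition 2, $q/(\rho^N\bar q)$ is constant. The asymptotics show that the constant is $1$.

*The equation with $\omega=b$.* We use the triangularisation method of [15]. Let $e(z)=(e^{\pi bz},e^{-\pi bz})^{T}$, let $S_\pm$ shift $x$ by $\pm ib/2$, and put
$$\mathsf L=\begin{pmatrix}0&1\\-1&0\end{pmatrix}\Big[e(-\alpha-x)e(x+\beta)^TS_+-e(\alpha-x)e(x-\beta)^TS_-\Big].$$
Only the off-diagonal entries depend on $u$, and they are linear in $e^{\pm\pi bu}$. So $\mathsf t(u)=\operatorname{tr}\mathsf L_N\cdots\mathsf L_1$ is a Laurent polynomial in $e^{2\pi bu}$ of degree at most $(N-1)/2$.

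Let $f=W_\alpha(x-y)W_\beta(x+y')$, and let $f_\pm$ be the same function at $u\pm ib$. With $f_0=W_{\alpha+ib/2}(x-y)W_{\beta+ib/2}(x+y')$, equation (B.1) gives
$$S_\pm f=c_b(x-y\mp\alpha)\,c_b(x+y'\mp\beta)f_0,$$
$$f_+=c_b(x-y-\alpha)\,c_b(x-y+\alpha)f_0,\qquad f_-=c_b(x+y'-\beta)\,c_b(x+y'+\beta)f_0 .$$
It follows that
$$(\mathsf Lf)\,e(y')=2\sinh(2\pi b\alpha)f_-\,e(y),\qquad \det(\mathsf Lf)=4\sinh(2\pi b\alpha)\sinh(2\pi b\beta)f_+f_- .$$
Take $(x,y,y')=(x_r,y_r,y_{r-1})$ at site $r$. The product of these matrices is then triangular, so
$$\mathsf t(u)\mathsf Y(u)=(2\sinh2\pi b\alpha)^N\,\mathsf Y(u-ib)+(2\sinh2\pi b\beta)^N\,\mathsf Y(u+ib).$$
For real $u$ all the shifts are legitimate, because $b<\eta$. Apply this identity to $\Phi^{-1}\Psi$ and evaluate at a real point where $\Psi\ne0$. We get (3.2) with $t_b=i^{-N}(\mathsf t\Psi)/\Psi$. Iterating (3.2) upwards and downwards proves item 1 and extends the asymptotics to every horizontal strip.

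*The Wronskian.* For either $\omega$, define $t_\omega$ by (3.2), and let $u_\pm=u\pm i/2\omega$. Direct substitution gives
$$\big[t_\omega(u_+)-t_\omega(u_-)\big]q(u_+)q(u_-)=c_\omega(u+\sigma)^N\mathcal W(u+\tfrac{i\omega}2)-c_\omega(u-\sigma)^N\mathcal W(u-\tfrac{i\omega}2).\tag{3.4}$$
By (B.1), $t_\omega$ is therefore $i/\omega$-periodic if and only if $\mathcal W/W_\sigma^N$ is $i\omega$-periodic. Take $\omega=b$. In $|\operatorname{Im}u|\le b/2$, the only possible poles of $\mathcal W$ are at $\pm s$, of order at most $N$. There $W_\sigma$ has simple poles, and it has no zeros in this strip. So the periodic quotient is entire. It tends to $1$ at both ends, which proves (3.3).

*The equation with $\omega=1/b$.* By (3.4), $t_{1/b}$ is $ib$-periodic. The right side of (3.2) is holomorphic in $|\operatorname{Im}u|\le b$, since the zeros of its coefficients cancel the poles in item 1.

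For $-b\le\operatorname{Im}u\le0$, the values $q(u)$ and $q(u+ib)$ cannot both vanish. Otherwise $\mathcal W(u+i\eta)=0$ if $\operatorname{Re}u\ne-s$, and $\mathcal W(u-i\delta)=0$ if $\operatorname{Re}u\ne s$. Both are impossible, since $W_\sigma$ has no zeros in $|\operatorname{Im}u|<2\eta$.

So $t_{1/b}$ is entire. It is $O(e^{\pi N|\operatorname{Re}u|/b})$ and $N$ is odd, which gives the bound on its degree. ∎

### 3.3 The zeros

For real $x$ put
$$h_\omega(x)=\rho(x)^{-N/2}\,c_\omega(x+s+\tfrac{i\omega}2)^Nq(x+i\omega),$$
with a continuous square root. By item 2 and (B.1), $q\rho^{-N/2}$ is real on $\mathbb R$ and
$$2\operatorname{Re}h_\omega=t_\omega\,q\,\rho^{-N/2}.\tag{3.5}$$
The right side is $o(|h_\omega|)$ at infinity. Hence $\arg h_\omega\to\pi/2$ modulo $\pi$ at both ends.

**Proposition 4.** *The function $q$ has no zeros in $0<\operatorname{Im}u\le1/b$, and its pole at $-s+i\eta$ has order exactly $N$. Its real zeros are simple. If there are $M$ of them, then $\arg h_b$ decreases in total by $\pi(N+M)$, and takes each intermediate value in $\pi/2+\pi\mathbb Z$ exactly once.*

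*Proof.* Let $M$ count the real zeros with multiplicity. Set $c(u)=c_\omega(u+s-i\omega/2)$ and $F=c^Nq$. By item 1, $F$ is holomorphic in $0\le\operatorname{Im}u\le\omega$.

For a function $f$ on this strip, let $n(f)$ count its zeros, with weight $\frac12$ on the boundary. Let $I_y(f)$ be the increment of $\arg f$ along $\operatorname{Im}u=y$, $|\operatorname{Re}u|\le T$, with the jumps at zeros omitted. As $T\to\infty$, the argument principle gives
$$I_\omega(F)=I_0(F)+2\pi N\omega(\omega-\eta)-2\pi n(F)+o(1),$$
$$-I_0(c)=I_\omega(c)=I_0(c)+2\pi\omega^2-2\pi n(c)+o(1).$$
The zeros of $c$ are symmetric about $\operatorname{Im}u=\omega/2$. None lies on that line, and $q$ is regular below it. So $n(F)=\frac12(M+Nn(c))+n'$, where $n'\ge0$ counts all the remaining zeros of $F$. Since $2\omega\eta=\omega^2+1$, the total increment of $\arg h_\omega$ is
$$\lim_{T\to\infty}\big(I_\omega(F)-I_0(q)\big)=-\pi(N+M+2n').$$

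Therefore $\operatorname{Re}h_\omega$ is not identically zero, and it vanishes at no fewer than $N+M+2n'-1$ distinct points. By (3.5) it has at most $N-1+M$ real zeros, counted with multiplicity. Hence $n'=0$, these zeros are simple, and each intermediate level is attained once. Using both values of $\omega$ gives all the claims. ∎

### 3.4 The integral equations

Define $X(\theta)=q(u)/\nu(u)^N$, and put
$$\Xi(\theta)=\frac{\cosh\Theta-\cosh\theta}{\cosh\Theta+\cosh\theta},\qquad \kappa(\theta)=2\arctan\frac{\sinh\theta}{\cosh\Theta},\qquad\chi=\pi-\vartheta .$$
Let $\theta_1<\dots<\theta_M$ be the real zeros of $X$, and let $B(\theta)=\prod_j\tanh\frac{\theta-\theta_j}2$.

**Proposition 5.** *We have $\epsilon=(-1)^M$. There is a bounded smooth real function $L=\log(1+Y)$, with $L(\pm\infty)=-\log2$, such that*
$$X(\theta)=B(\theta)\exp\int\frac{L(\theta')\,d\theta'}{2\pi\cosh(\theta-\theta')},\qquad Y=\Xi^N\prod_jD(\cdot-\theta_j)\,e^{\varphi*L}.\tag{3.6}$$
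*There is a label $\mathbf k$ with $|k_j|\le(N-1)/2$ such that*
$$2\pi k_j=N\kappa(\theta_j)+(\psi*L)(\theta_j)-\sum_{i<j}\chi(\theta_j-\theta_i)+\sum_{i>j}\chi(\theta_i-\theta_j).\tag{3.7}$$
*Finally, with $\ell=-\log(1-\Xi(0)^N)$,*
$$L\le\ell,\qquad\varphi*|L|\le4(\ell+\log2).\tag{3.8}$$

*Proof.* By Propositions 3 and 4 and Appendix B, $X$ is real on $\mathbb R$ and holomorphic near $|\operatorname{Im}\theta|\le\pi/2$. Its only zeros there are the $\theta_j$. Its limits at $+\infty$ and $-\infty$ are $2^{-1/2}$ and $\epsilon2^{-1/2}$, so $\epsilon=(-1)^M$. By (B.7), relation (3.3) becomes
$$|X(\theta+\tfrac{i\pi}2)|^2=1+Y(\theta),\qquad Y(\theta)=\Xi(\theta)^N\,|X(\theta+\tfrac{i\pi}2-i\gamma)|^2 .$$
The Poisson formula for the bounded function $\log(X/B)$ now gives (3.6).

By (B.9), $h_b/\overline{h_b}=e^{-iN\kappa}X(\theta+i\gamma)/X(\theta-i\gamma)=(-1)^Me^{-i\zeta}$, where
$$\zeta(\theta)=N\kappa(\theta)+(\psi*L)(\theta)+\sum_i\vartheta(\theta-\theta_i),\qquad\zeta(\pm\infty)=\pm\pi(N+M).$$
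By Proposition 4, $\zeta$ takes each value $2\pi l-\pi(N+M)$ with $0<l<N+M$ exactly once. By continuity it takes them in increasing order. By (3.5), the $\theta_j$ correspond to some $l_1<\dots<l_M$. Setting $k_j=l_j-j-(N-1)/2$ gives (3.7).

Since $D<1$, we have $e^{\sup L}\le1+\Xi(0)^Ne^{\sup L}$, which gives $L\le\ell$.

For the second bound, note that $L\ge0$ on $[-\Theta,\Theta]$, and $e^L\ge1-e^{\varphi*L}$ elsewhere. Put $f=\ell-L\ge0$ and $C_0=\ell+\log2$. Then $\varphi*f\le C_0$ on the closure of $O=\{f>C_0\}$. At any other point, compare with the nearest points of $\overline O$ on the left and on the right. As $\varphi$ decreases in $|\theta|$, this gives $\varphi*(f1_O)\le2C_0$. Hence $\varphi*f\le3C_0$, and (3.8) follows. ∎

## 4 Spectrum of the $Q$-operator

**Proposition 6.** *For every label with $|k_j|\le(N-1)/2$, the eigenvectors carrying this label span a space of dimension one.*

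To prove this we fix $N$ and $\Theta$, let $\gamma$ vary in $(0,\gamma_0]$ with $\gamma_0<\pi/2$, and continue to the free model at $\gamma=0$.

### 4.1 A continuous family

Let $w_a=W_a/W_a(0)$ and $\mathsf X_\gamma(\theta)=W_s(0)^N\nu(u)^{-N}\mathsf Q(u)$. Its eigenvalues are the functions $X$, up to constant phases. By (B.8) its kernel is
$$e^{-iNI(\theta)}\prod_r\frac{w_\alpha(x_r-y_r)\,w_\beta(x_{r+1}+y_r)}{w_s(y_r+y_{r+1})}.$$
Let $\theta_*=(\pi/2-\gamma_0)/2$ and $\Sigma=\{|\operatorname{Im}\theta|\le\theta_*\}$. On $\Sigma$, the numbers $b\operatorname{Im}\alpha$ and $b\operatorname{Im}\beta$ stay in a compact subset of $(0,\frac12)$. So (B.10) shows two things:

- The kernel is bounded. For fixed $(x,y)$ it extends continuously to $\gamma\in[0,\gamma_0]$, $\theta\in\Sigma\cup\{\pm\infty\}$.
- For bounded $\theta$ it is $O(e^{-c(|x|+|y|)})$, uniformly in $\gamma$. Hence $\mathsf X_\gamma(\theta)$ is continuous in Hilbert–Schmidt norm.

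### 4.2 The free model

At $\gamma=0$, the kernel of $\mathsf X=\mathsf X_0(\theta)$ is a non-zero multiple of
$$\exp i\pi\sum_r\big[t_-(x_r-y_r)^2+t_+(x_{r+1}+y_r)^2-t_0(y_r+y_{r+1})^2\big],$$
where $t_\pm=\tanh(\frac{\Theta\pm\theta}2+\frac{i\pi}4)$ and $t_0=\tanh\Theta$. One has $\operatorname{Im}t_\pm>0$, $\ t_0(t_-+t_+)=1+t_-t_+$ and $t_-/t_+=e^{i\kappa(\theta)}$.

For $z^N=1$ put $x_z=\sum_rz^{-r}x_r$, define $\mathsf p_z$ likewise, and let $d=|1+z|^2\in(0,4]$. Differentiating the kernel gives
$$\mathsf p_z\mathsf X=(t_-+t_+)x_z\mathsf X+(t_+z^{-1}-t_-)\mathsf Xx_z,$$
$$\mathsf X\mathsf p_z=(t_--t_+z)x_z\mathsf X+(t_0d-t_--t_+)\mathsf Xx_z .$$
Therefore, if $\mu^2-t_0d\,\mu+d=0$,
$$(t_-+t_+-\mu)\,\mathsf X(\mathsf p_z-\mu x_z)=(t_--t_+z)(\mathsf p_z-\mu x_z)\mathsf X .$$
The two roots $\mu$ are non-real and independent of $\theta$. The root with $\operatorname{Im}\mu>0$ gives annihilation operators with a Gaussian vacuum, and its conjugate gives creation operators.

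The vacuum is thus an eigenvector. Its eigenvalue never vanishes, being a multiple of a convergent Gaussian integral. Each creation operator multiplies the eigenvalue by $(t_--t_+z)/(t_-+t_+-\mu)$, with $\operatorname{Im}\mu<0$. This factor has exactly one real zero, which is simple and lies at $e^{i\kappa(\theta)}=z$.

So the Fock basis diagonalises $\mathsf X_0$ with simple joint spectrum. For each label, exactly one basis vector has its real zeros at $\kappa(\theta_j)=2\pi k_j/N$. We assign that label to it.

### 4.3 Continuation in the coupling

We show that the dimension in Proposition 6 is locally constant on $[0,\gamma_0]$. By Section 4.2 it then equals one.

Uniformly in $\gamma$ we have $\varphi*\cosh^{-1}\ge c\cosh^{-1}$, where $\cosh^{-1}=1/\cosh$. So (3.8) bounds $\int|L|/\cosh\theta$, and (3.6) gives
$$|X(i\theta_*)|\ge c^{M+1}\quad\text{uniformly in }\gamma\in(0,\gamma_0].\tag{4.1}$$

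Fix a label and let $\gamma_m\to\gamma$, with $\gamma_m>0$. By (4.1), there is an $\varepsilon>0$ such that every eigenvector with this label, at $\gamma_m$ or at $\gamma$, has $|X(i\theta_*)|>\varepsilon$. Choose it outside the spectrum of $|\mathsf X_\gamma(i\theta_*)|$. The spectral projections of $|\mathsf X_{\gamma_m}(i\theta_*)|$ onto $(\varepsilon,\infty)$ then have finite rank and converge in norm.

Along a subsequence, orthonormal bases of their ranges made of eigenvectors converge to such a basis at $\gamma$. It remains to prove that if $\Psi_m\to\Psi$, then $\Psi_m$ eventually has the label of $\Psi$.

The eigenvalue equation and the exponential bound give $\Psi_m\to\Psi$ in $L^1$. So the eigenvalues converge uniformly on $\Sigma\cup\{\pm\infty\}$. Their modulus at infinity is $2^{-1/2}$, so no zero escapes. By Hurwitz's theorem, $M$ is eventually constant and the $\theta_j$ converge.

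The functions $X_m/B_m$ are zero-free, positive on $\mathbb R$ and bounded by $e^{\ell/2}$. By Vitali's theorem their logarithms converge locally uniformly in $|\operatorname{Im}\theta|<\pi/2$. Hence the functions
$$\psi*L_m=-2\operatorname{Im}\log(X_m/B_m)(\cdot+i\gamma_m)$$
converge locally uniformly, and the limit is $0$ if $\gamma=0$.

If $\gamma>0$, (3.7) now shows that the integers $k_j$ converge to those of $\Psi$.

If $\gamma=0$, consider the zeros that merge at $\kappa=2\pi k/N$. We have $\chi>0$, and $\chi\to0$ at positive distances. So (3.7) gives $k_j\ge k$ for the first of these zeros and $k_j\le k$ for the last. As the $k_j$ are non-decreasing, they all equal $k$. ∎

## 5 The scaling limit

We now prove Theorem 2. Here $b$ and $\xi$ are fixed, and $N\asymp N'\asymp e^\Theta$. Unless stated otherwise, constants are independent of $\Delta$ and of the label.

With $u=u_0+s$ and $v=u_0-s$, comparison of kernels gives $Z_{N,N'}=\operatorname{Tr}\big(\mathsf Y(u)\mathsf Y(\bar v)^\dagger\Pi\big)^{N'}$. Since $\mathsf Y(u)\mathsf Y(\bar v)^\dagger=\mathsf Q(u)\mathsf Q(\bar v)^\dagger$, Propositions 5 and 6 give
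$$\mathfrak z^{-NN'}Z_{N,N'}=\sum_{\mathbf k:\,|k_j|<N/2}\Lambda_{\mathbf k}^{N'},$$
where
$$\Lambda_{\mathbf k}=(-1)^MX(\Theta+i\xi)X(-\Theta+i\xi)=\prod_j\Xi(\theta_j-i\xi)\;\exp\int L(\theta)\,\kappa'(\theta-i\xi)\frac{d\theta}{2\pi}.\tag{5.1}$$

### 5.1 Uniform bounds

Put
$$g(\theta)=Ne^{-||\theta|-\Theta|},\qquad\mathcal G=\sum_jg(\theta_j).$$
The identity $\big|\frac{1-z}{1+z}\big|^2=1-\frac{4\operatorname{Re}z}{|1+z|^2}$ gives $|\Xi(\theta-i\xi)|^N\le e^{-cg(\theta)}$, and the same with $\xi=0$. Also $N|\kappa'(\theta-i\xi)|\le Cg(\theta)$.

Since $\Xi(0)^N\le e^{-N\Delta}$, the bounds (3.8) are uniform. The functions $|\psi|$, $|\varphi'|$ and $e^{-|\theta|}$ are at most $C\varphi$. Hence
$$|\psi*L|+|\varphi'*L|\le C,\qquad |Y|\le C|\Xi|^N,\qquad\int_a^{a+1}|L|\le Ce^{-cg(a)}.\tag{5.2}$$
For the last bound, use $|L|\le2|Y|$ where $g$ is large, and (3.8) elsewhere.

As $g$ is piecewise exponential, it follows that $\int|L|g^p\le C_p$ for every $p\ge1$. So (5.1) gives
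$$|\Lambda_{\mathbf k}|^{N'}\le Ce^{-c\mathcal G}.\tag{5.3}$$

We shall also use that
$$e^{-(\theta-\theta')}\le g(\theta)g(\theta')/N^2\qquad\text{for }\theta'\le\Theta<\theta .\tag{5.4}$$
The kernels $\psi$ and $\varphi'$ are $O(e^{-|\theta|})$, and so is $\chi$ on $\mathbb R_+$. Consider the terms in which one of them links a root, or $L$, on one side of $\Theta$ to a root, or $L$, on the other side. By (5.4), these terms add up to $O(\varrho)$, where $\varrho=(1+\mathcal G)^2/N^2$.

### 5.2 A sum rule at the edge of the Brillouin zone

**Proposition 7.** *Let $J=\{j:\theta_j>\Theta\}$. Uniformly over all labels,*
$$\sum_{j\in J}N\big(\pi-\kappa(\theta_j)\big)-\frac1{2\pi}\int_\Theta^\infty2gL\,d\theta=2\pi\sum_{j\in J}\Big(\frac N2-k_j\Big)+\frac\pi{24}+O(\varrho).\tag{5.5}$$
*The mirror statement holds for $\theta_j<-\Theta$.*

*Proof.* Sum (3.7) over $J$. The terms $\chi$ internal to $J$ cancel, so
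$$\sum_JN\big(\pi-\kappa(\theta_j)\big)=2\pi\sum_J\Big(\frac N2-k_j\Big)+\sum_J(\psi*L)(\theta_j)+O(\varrho).\tag{5.6}$$

We now use the dilogarithm trick of [8, 16]. Integrate
$$(\log|Y|)'=N(\log|\Xi|)'+2\pi\sum_j\psi(\cdot-\theta_j)+\varphi'*L$$
against $L$ over $(\Theta,\infty)$. There $Y\le0$, with $Y(\Theta)=0$ and $Y(\infty)=-\frac12$. So the left side gives
$$\int_0^{1/2}\log(1-t)\frac{dt}t=-\frac{\pi^2}{12}+\frac{\log^22}2 .$$

On the right, let $L_+=L1_{(\Theta,\infty)}$. Since $\varphi'$ is odd,
$$\int_{-\infty}^TL_+\,(\varphi'*L_+)=\int_{\theta<T}\int_{\theta'>T}L_+(\theta)\varphi'(\theta-\theta')L_+(\theta')\,d\theta'\,d\theta\ \xrightarrow[T\to\infty]{}\ \frac{\log^22}2 .$$
The terms with $\psi$ give $-2\pi\sum_J(\psi*L)(\theta_j)+O(\varrho)$.

For $\theta\ge\Theta+1$ we have $N(\log|\Xi|)'=2g+O((g+g^3)/N^2)$. On $[\Theta,\Theta+1]$ we have $|L|\le C|\Xi|^N$, so both $N(\log|\Xi|)'$ and $2g$ contribute $O(e^{-cN})$. Altogether,
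$$\int_\Theta^\infty2gL\,d\theta=-\frac{\pi^2}{12}+2\pi\sum_J(\psi*L)(\theta_j)+O(\varrho).$$
Combining this with (5.6) proves (5.5). ∎

### 5.3 The limit of one eigenvalue

Fix a label $\mathbf k$ and two finite multisets $\mathbf n^\pm$ of elements of $\mathbb N+\frac12$. For large $N$, consider the lattice label formed by $\mathbf k$ together with the integers $\pm(N/2-n)$, $n\in\mathbf n^\pm$. In this subsection, constants may depend on these data.

By (3.7) and (5.2), $N\kappa(\theta_j)-2\pi k_j$ is bounded. So the roots belonging to $\mathbf k$ stay bounded. Those belonging to $\mathbf n^\pm$ satisfy $\pm\theta_j\ge\Theta+\log N-C$. In particular $\mathcal G$ is bounded.

By (5.2), the functions $\varphi*L$ are bounded and equicontinuous. So every sequence has a subsequence along which the bounded roots converge and $L$ converges locally uniformly. The convolutions pass to the limit by (5.2), and the distant roots drop out. Also $\Xi^N\to e^{-R\cosh\theta}$ and $N\kappa\to R\sinh\theta$. So the limit solves (2.1)–(2.2) with label $\mathbf k$. By Proposition 1, the whole sequence converges.

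On $[-\Theta,\Theta]$ we have $0\le L\le Ce^{-c\cosh\theta}$. By dominated convergence, the contribution of this interval and of the bounded roots to $\Lambda^{N'}$ tends to
$$\exp\Big(-R'\sum_j\cosh(\theta_j-i\xi)+R'\!\int L\cosh(\theta-i\xi)\frac{d\theta}{2\pi}\Big)=e^{-R'(E_{\mathbf k}\cos\xi-iP_{\mathbf k}\sin\xi)} .$$

For $\theta>\Theta$ we have $N\kappa'(\theta-i\xi)=2ge^{i\xi}+O((g+g^3)/N^2)$. At each root with $\theta_j>\Theta$,
$$N\log\big(-\Xi(\theta_j-i\xi)\big)=-e^{i\xi}N\big(\pi-\kappa(\theta_j)\big)+o(1).$$
So the contribution of $(\Theta,\infty)$ is determined by (5.5). The mirror argument treats $(-\infty,-\Theta)$. As $N'$ is odd, we obtain
$$\Lambda^{N'}\to e^{-R'(E_{\mathbf k}\cos\xi-iP_{\mathbf k}\sin\xi)}\prod_\pm(-1)^{\#\mathbf n^\pm}\exp\Big(-2\pi\frac{R'}Re^{\pm i\xi}\Big(\frac1{48}+\sum_{n\in\mathbf n^\pm}n\Big)\Big).\tag{5.7}$$
Summing the right side over $\mathbf n^\pm$ gives $|\mathfrak f(\tau)|^{-2}$ times the term $\mathbf k$ of $\mathcal Z(R,\tau)$.

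### 5.4 Summation over all states

For a lattice label, set
$$H=\sum_j\min\big(|k_j|+1,\ \tfrac N2-|k_j|\big).$$
We claim that, uniformly over all labels,
$$H\le C\big(1+\mathcal G+\mathcal G^2/N^2\big).\tag{5.8}$$

The roots with $|\theta_j|>\Theta$ obey this bound by (5.5) and its mirror, since $N(\pi-|\kappa|)\le Cg$ there.

On $[-\Theta,\Theta]$ we have $1+N|\kappa|\le Cg$. In particular this interval holds at most $C\mathcal G$ roots. Those with $k_j>0$ form a block of consecutive indices, ending with the last root not exceeding $\Theta$. Sum (3.7) over this block:

- the internal terms $\chi$ cancel;
- the terms involving roots on its left are negative;
- the terms involving roots on its right are $O(\varrho)$.

So $\sum k_j\le C(\mathcal G+\varrho)$ over the block. The negative $k_j$ are treated symmetrically. This proves (5.8).

By (5.3) and (5.8),
$$|\Lambda_{\mathbf k}|^{N'}\le C\exp\big(-c\min(H,N\sqrt H)\big).$$

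Since $M\le2H$, at most $(2h+3)^N$ labels have $h\le H<h+1$. The labels with $H>N^2$ therefore contribute at most
$$C\sum_{h\ge N^2}\big((2h+3)e^{-c\sqrt h}\big)^N\longrightarrow0 .$$

Encode each remaining label as a triple $(\mathbf k,\mathbf n^+,\mathbf n^-)$, sorting each $k_j$ according to which entry realises the minimum in $H$. In terms of the triple, $H=\sum(|k|+1)+\sum n$ does not depend on $N$. The term is bounded by $Ce^{-cH}$, which is summable over all triples. Dominated convergence and (5.7) give both the absolute convergence of $\mathcal Z$ and the limit in Theorem 2. ∎

## Conclusion

The TBA levels of the sinh-Gordon model form a modular invariant spectrum in every volume. Their partition function is the scaling limit of a Faddeev–Volkov partition function, up to an explicit free-field factor.

We have not identified these levels with those of the Hamiltonian constructed in [11]. We have also not treated $b=1$, nor the regime $|b|=1$ that corresponds to the reality condition of [1]. There the two periods are no longer real, and the counting argument of Proposition 4 does not apply.

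## Appendix A Unique solvability of the continuum equations

We prove Proposition 1.

### A.1 Reduction to a non-degeneracy statement

Fix $\mathbf t=(\theta_1,\dots,\theta_M)\in\mathbb R^M$. Every bounded solution of (2.1) satisfies $0\le L\le-\log(1-e^{-R})$. On this set, (2.1) is a contraction of ratio $e^{-R}$ in the supremum norm; compare [17, 5]. So there is a unique solution $L$, and it is smooth in $(\mathbf t,R)$. For large $R$, both $L$ and $\partial_{\mathbf t}L$ are $O(e^{-R})$, uniformly in $\mathbf t$.

Let $\mathcal F_j(\mathbf t,R)$ be the left side of (2.2) minus its right side. The zeros of $\mathcal F$ are bounded, locally uniformly in $R$. At a zero the $\theta_j$ are distinct, because the right sides of (2.2) are distinct.

For large $R$, the positivity of $\vartheta'$ gives $\langle v,\partial_{\mathbf t}\mathcal F\,v\rangle\ge(R-Ce^{-R})|v|^2$. So there is then exactly one zero, as in [5]. If $\partial_{\mathbf t}\mathcal F$ is invertible at every zero, the number of zeros is independent of $R$. It remains to prove this invertibility.

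Suppose that $\mathcal F=0$ and $\partial_{\mathbf t}\mathcal F\,v=0$ for a real $v\ne0$. A dot will denote the derivative along $\mathbf t+\varepsilon v$ at $\varepsilon=0$.

### A.2 The linearised Baxter equation

Define $X$ by the first formula in (3.6), and put $Q(\theta)=e^{-R\cosh\theta/(2\sin\gamma)}X(\theta)$. Then (2.1) becomes
$$Q(\theta+\tfrac{i\pi}2)Q(\theta-\tfrac{i\pi}2)=1+Y(\theta),\qquad Y(\theta)=Q(\theta+\tfrac{i\pi}2-i\gamma)Q(\theta-\tfrac{i\pi}2+i\gamma).\tag{A.1}$$
By (2.1), $Y$ is holomorphic in $|\operatorname{Im}\theta|<\gamma$, and decays doubly exponentially on closed substrips. So the first relation continues $X$ holomorphically past $|\operatorname{Im}\theta|\le(\pi+\gamma)/2$. On this wider strip, $X$ and $1/X$ are bounded for large $|\operatorname{Re}\theta|$.

In the original strip,
$$f:=\frac{\dot Q}Q=-\sum_j\frac{v_j}{\sinh(\theta-\theta_j)}+\int\frac{\dot L(\theta')\,d\theta'}{2\pi\cosh(\theta-\theta')},$$
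where $\dot L$ is smooth and decays doubly exponentially. Use $1/\cosh z=2e^{-z}-e^{-2z}/\cosh z$, and then (A.1). Uniformly in the wider strip, and for some constant $f_1$, we get
$$f=O(e^{-|\operatorname{Re}\theta|})\ \text{ at both ends},\qquad f=f_1e^{-\theta}+O(e^{-2\operatorname{Re}\theta})\ \text{ as }\operatorname{Re}\theta\to+\infty.\tag{A.2}$$

Let $\gamma'=\pi-\gamma$ and
$$T(\theta)=\frac{Q(\theta+i\gamma)+Q(\theta-i\gamma)}{Q(\theta)}.$$
By (A.1) at $\theta\pm i\gamma/2$, the function $T$ takes the same values on the two lines $\operatorname{Im}\theta=\pm\gamma'/2$. Its numerator at $\theta_j$ is $\pm2|Q(\theta_j+i\gamma)|\sin(\mathcal F_j/2)$, which is $O(\varepsilon^2)$. So $\dot T$ has no poles. It is entire and $i\gamma'$-periodic.

Put
$$K(\theta)=Q(\theta-\tfrac{i\gamma}2)\dot Q(\theta+\tfrac{i\gamma}2)-Q(\theta+\tfrac{i\gamma}2)\dot Q(\theta-\tfrac{i\gamma}2).$$
This function is holomorphic near $|\operatorname{Im}\theta|\le\gamma/2$ and satisfies $\bar K=-K$. For real $x$,
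$$2\operatorname{Re}K(x+\tfrac{i\gamma}2)=Q(x)^2\,\dot T(x).\tag{A.3}$$

If $\dot T\equiv0$, then $K$ is $i\gamma$-periodic and decays, so $K\equiv0$. This makes $f$ periodic with period $i\gamma$. But $f$ has a pole at some $\theta_j$ and is regular at $\theta_j+i\gamma$. So neither $\dot T$ nor $K$ vanishes identically.

### A.3 Counting zeros

Define the locally Lipschitz functions
$$U(x)=\int_{-\gamma'/2}^{\gamma'/2}\log|\dot T(x+iy)|\,dy,\qquad V(x)=\int_{-\gamma/2}^{\gamma/2}\log|K(x+iy)|\,dy .$$
By (A.2), for large $|x|$ the two integrands are at most, respectively,
$$\frac{R\cosh x}{2\sin\gamma}\big(\cos y-\cos(|y|+\gamma)\big)-|x|+C,\qquad-\frac{R\cosh x}{\sin\gamma}\cos\frac\gamma2\,\cos y-|x|+C .$$
The leading terms integrate to $R\cosh x$ and $-R\cosh x$. Thus $\Omega(x)=(U+V)(x)+(U+V)(-x)$ satisfies, as $x\to+\infty$,
$$\Omega(x)\le-2\pi x+C,\qquad\text{and}\qquad\Omega(x)\le-3\pi x+C\ \text{ if }f_1=0.\tag{A.4}$$

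We now bound $\Omega$ from below. For almost every $x>0$, the argument principle shows that $\dot T$ has $(U'(x)-U'(-x))/2\pi$ zeros per period in $|\operatorname{Re}\theta|<x$.

Apply the same principle to $K$, using $\bar K=-K$. It shows that $\arg K$ decreases along $[-x,x]+i\gamma/2$ by at least $-(V'(x)-V'(-x))/2$. If $K$ vanishes on this segment, apply the argument to $K+i\varepsilon$ for generic small real $\varepsilon$. This changes neither the symmetry nor (A.3).

Let $d(x)\in(0,1]$ be the distance from $\pi^{-1}\arg K(x+i\gamma/2)$ up to the next element of $\mathbb Z+\frac12$. By (A.3), the number of sign changes of $\dot T$ on $[-x,x]$ is at least
$$-\frac{V'(x)-V'(-x)}{2\pi}-d(x).$$
Comparing the two counts gives $\Omega'(x)\ge-2\pi d(x)$ almost everywhere.

If $f_1=0$, this gives $\Omega(x)\ge-2\pi x-C$, contradicting (A.4).

If $f_1\ne0$, then $\arg K(x+i\gamma/2)=-\frac R2\sinh x+\text{const}+o(1)$. So $d$ has mean value $\frac12$, and $\Omega(x)\ge-\pi x-o(x)$. This again contradicts (A.4).

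Hence $\partial_{\mathbf t}\mathcal F$ is invertible at every zero. ∎

## Appendix B Special functions

### B.1 The hyperbolic gamma function and the weights

For $|\operatorname{Im}z|<\eta$ let
$$\log G(z)=i\int_0^\infty\Big(\frac{\sin2zt}{2\sinh(bt)\sinh(t/b)}-\frac zt\Big)\frac{dt}t .$$
We use the following facts from [18]. The function $G$ is meromorphic. Its zeros are $i\eta+ib\mathbb N+ib^{-1}\mathbb N$, and its poles are the opposite points. For $\omega\in\{b,1/b\}$,
$$G(z+\tfrac{i\omega}2)=c_\omega(z)\,G(z-\tfrac{i\omega}2),\qquad G(-z)=\bar G(z)=1/G(z).\tag{B.1}$$
As $\operatorname{Re}z\to\pm\infty$ in a horizontal strip, $G(z)\sim\exp(\mp i(\pi z^2/2+\chi_0))$ for a real constant $\chi_0$.

Define
$$W_a(x)=\frac{G(x-a)}{G(x+a)},\qquad A(a)=G(i\eta-2a).$$
Then $W_a$ is even, $\bar W_a=W_{-\bar a}$ and $A(a)A(a^*)=1$. Also $W_a(x)\sim e^{2\pi iax}$ as $\operatorname{Re}x\to+\infty$. For real $x$, and $\operatorname{Im}a$ in a compact subset of $(0,\eta)$,
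$$|W_a(x)|\asymp e^{-2\pi\operatorname{Im}a\,\max(|x|,|\operatorname{Re}a|)},\qquad W_a(x)\sim e^{\pm i(\pi x^2+\pi a^2+2\chi_0)}\quad(\operatorname{Re}a\to\pm\infty).\tag{B.2}$$

We quote the Fourier and star–triangle relations; see [4, 13, 14]. All indices have imaginary part in $(0,\eta)$. First,
$$\int W_a(x)e^{2\pi ixp}\,dx=A(a)W_{a^*}(p).\tag{B.3}$$
Second, if $a_1+a_2+a_3=2i\eta$,
$$\int\prod_{j=1}^3W_{a_j}(z-x_j)\,dz=\prod_{j\in\mathbb Z_3}A(a_j)\,W_{a_j^*}(x_{j+1}-x_{j+2}).\tag{B.4}$$

Now let $a_1+\dots+a_4=2i\eta$ and $a_0=i\eta-a_1-a_2$, with $0<\operatorname{Im}a_0<\eta$. Use (B.4) to expand $W_{a_1}(y-x_1)W_{a_2}(y-x_2)W_{a_0}(x_1-x_2)$ as a star, and then use it again to integrate over $y$. This gives
$$\int\prod_{j=1}^4W_{a_j}(y-x_j)\,dy=\frac{W_{a_0}(x_3-x_4)}{W_{a_0}(x_1-x_2)}\prod_{j=1}^4A(a_j)\int W_{a_2^*}(z-x_1)W_{a_1^*}(z-x_2)W_{a_4^*}(z-x_3)W_{a_3^*}(z-x_4)\,dz.\tag{B.5}$$

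### B.2 The normalising function

For $|\operatorname{Im}u|<\eta$ let
$$\log\nu(u)=i\int_0^\infty\Big(\frac\sigma t-\frac{\cos(2ut)\sin(2\sigma t)}{2\cosh(2\eta t)\sinh(bt)\sinh(t/b)}\Big)\frac{dt}t.\tag{B.6}$$
Up to normalisation, this is the function used in [5]. Comparing integrands gives
$$\nu(u+i\eta)\nu(u-i\eta)=W_\sigma(u),\qquad\nu(u+i\delta)\nu(u-i\delta)=-\Xi(\theta)W_\sigma(u),\qquad\nu=\rho\,\bar\nu .\tag{B.7}$$
The first two identities are checked for $\operatorname{Im}s$ slightly negative and then continued. The second uses $\cosh2\eta t-\cosh2\delta t=2\sinh(bt)\sinh(t/b)$, together with
$$\int_0^\infty\frac{\sin2zt}{t\cosh2\eta t}\,dt=2\arctan\tanh\frac{\pi z}{4\eta}.$$
In the same way, $\nu(u)=W_\alpha(0)W_\beta(0)\,e^{iI(\theta)}$, where
$$I(\theta)=\int_0^\infty\frac{\sin((2\Theta+i\pi)t)\cos(2\theta t)}{2t\cosh(\gamma t)\cosh((\pi-\gamma)t)\cosh(\pi t)}\,dt .\tag{B.8}$$

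By the Riemann–Lebesgue lemma, $I(\pm\infty)=0$. So $\nu(u)\sim e^{\pm i\pi\sigma u}$ as $\operatorname{Re}u\to\pm\infty$. The second relation in (B.7) extends this to the closed strip $|\operatorname{Im}u|\le\eta$. It also shows that $\nu$ has no zeros there, and that its only poles there are simple ones at $\pm(-s+i\eta)$.

Finally, evaluate the second relation of (B.7) at $u+i\eta$ and the first at $u+i\delta$. With (B.1), their quotient gives
$$\frac{c_b(u+s+ib/2)\,\nu(u+ib)}{c_b(u-s-ib/2)\,\nu(u-ib)}=\Xi(\theta+\tfrac{i\pi}2)=e^{-i\kappa(\theta)}.\tag{B.9}$$

### B.3 The weights at weak coupling

Differentiating the integral for $\log G$ twice gives $(\log G)''=-i\pi m_b$, where for $|\operatorname{Im}z|<1/2b$
$$m_b(z)=\frac\pi2\int_{\mathbb R}\frac{\tanh(\pi bz+\pi b^2\lambda)}{\cosh^2\pi\lambda}\,d\lambda .$$
Hence, for real $x$ and $0\le\operatorname{Im}a<1/2b$,
$$\log w_a(x)=i\pi\int_{-|x|}^{|x|}(|x|-|y|)\,m_b(a+y)\,dy.\tag{B.10}$$

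If $\operatorname{Im}a>0$, then $\operatorname{Im}m_b(a+y)>0$, so $|w_a|\le1$. If moreover $ba$ stays in a compact subset of $0<\operatorname{Im}z<\frac12$, then $|w_a(x)|\le Ce^{-c|x|}$, uniformly in $b$.

The right side of (B.10) is continuous in $(b,ba)$, up to $b=0$ and up to $\operatorname{Re}(ba)=\pm\infty$. At $b=0$ it equals $i\pi x^2\tanh(\pi ba)$.
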